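\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\ve{\varepsilon}\def\la{\lambda}\def\si{\sigma}\def\ta{\tau}
\def\vh{\varphi}\def\om{\omega}\def\ze{\zeta}\def\p{\partial}
\def\C{\mathbb{C}}\def\N{\mathbb{N}}\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}\def\cN{\mathcal{N}}\def\fM{\mathfrak{M}}
\def\db{\overline{\partial}}
\let\on=\operatorname
\let\wh=\widehat
\let\wt=\widetilde
\let\ol=\overline
\renewcommand{\Im}{\on{Im}}

\title[Whitney's spectral theorem]
{On Whitney's spectral theorem\\ in ultradifferentiable classes}
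\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Whitney's spectral theorem says that closed ideals of smooth functions are determined by their images
under the Borel maps. It is known for strongly regular Denjoy--Carleman classes, where the Borel map is onto.
We prove it in every dimension for all Denjoy--Carleman and Braun--Meise--Taylor classes with the standard
convexity and stability properties, quasianalytic or not, of Roumieu and of Beurling type.
\end{abstract}

\maketitle

\section{Introduction}

For $a\in\R^n$ let $j^\infty_a$ be the Borel map, which assigns to a smooth function its Taylor series in $\C[[x-a]]$.
Let $\cE$ be a topological algebra of smooth functions on an open set $\Omega\subseteq\R^n$.
For a submodule $I\subseteq\cE^p$ let $\wh I_a$ be the $\C[[x-a]]$-module generated by $j^\infty_aI$.
The spectral problem asks whether
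\begin{equation}\label{eq:problem}
  \ol I=\{f\in\cE^p : j^\infty_af\in\wh I_a\text{ for all }a\in\Omega\}.
\end{equation}
We study it for Denjoy--Carleman classes, for Braun--Meise--Taylor classes, and for the classes
given by a weight matrix $\fM$, which comprise both.

The following is known.
\begin{enumerate}
\item For $\cE=C^\infty(\Omega)$, \eqref{eq:problem} is Whitney's spectral theorem \cite{Whitney48,Malgrange67}.
\item Chaumat and Chollet \cite{CC97} proved the spectral theorem for $\cE^{\{M\}}$ if $M$ is \emph{strongly regular},
i.e., strongly log-convex, of moderate growth, and strongly non-quasianalytic;
see also \cite[Theorem 10]{Thilliez08} and the earlier work \cite{Bruna80}.
They obtained it as an application of the Noetherianity of the ring $\Lambda^{\{M\}}$ of formal series with $M$-bounds.
For such $M$ this ring is the image of the Borel map.
\item Without strong non-quasianalyticity the Borel image of a non-analytic class is a proper subring of $\Lambda^{\{M\}}$;
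see \cite{Petzsche88,Rainer22}. For non-quasianalytic classes the optimal sequence spaces inside it are known,
and Nenning, Rainer, and Schindl \cite{NRS} determined how they are related. All of them involve a loss of regularity.
\item In quasianalytic classes there are no cutoff functions, and Weierstrass division fails \cite{Childress76}.
A linear system that is formally solvable at every point has a $C^\infty$-solution \cite{BM17}.
But Belotto da Silva and Kiro \cite{BK26} recently found quasianalytic classes in which the ideal
generated by $y^2+x^4$ is not closed and the local rings are not Noetherian.
\end{enumerate}
To our knowledge, \eqref{eq:problem} was open in several variables in the situations (3) and (4).
In this paper we show that it does not depend on the surjectivity of the Borel map, on moderate growth,
or even on non-quasianalyticity.

\begin{theorem}\label{thm:main}
Let $\cE=\cE^{\{\fM\}}(\Omega)$ with $\fM$ R-admissible, or $\cE=\cE^{(\fM)}(\Omega)$ with $\fM$ B-admissible.
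Then \eqref{eq:problem} holds for every submodule $I\subseteq\cE^p$.
\end{theorem}

Admissibility means that the sequences $m_k=M_k/k!$ are log-convex with $m_k^{1/k}\to\infty$
and that the class is stable under differentiation.
So the theorem covers $M_k=k!\,(\log(k+e))^{sk}$ for all $s>0$, and all concave weight functions $\om(t)=o(t)$.
It has the following dual form.

\begin{corollary}\label{cor:dual}
Every weak$^*$-closed submodule of $(\cE')^p$ is the weak$^*$-closed span of the distributions with one-point support
that it contains.
\end{corollary}

We also determine the closed ideals of the Borel image. Let $\cJ\subseteq\C[[x]]$ be the ring of Taylor series of
$\cE^{\{\fM\}}$-germs at $0\in\R^n$, with its inductive limit topology.

\begin{theorem}\label{thm:image}
Let $\fM$ be R-admissible. The closure of any ideal $J\subseteq\cJ$ is $\cJ\cap J\,\C[[x]]$.
Hence the closed ideals of $\cJ$ satisfy the ascending chain condition, and each is the closure of a finitely generated ideal.
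\end{theorem}

In the quasianalytic case $\cJ$ is the local ring of germs. So the closure of an ideal in the Silva topology is its closure in
the Krull topology (cf.\ \cite{Thilliez08,BK26}), and Noetherianity can fail only through non-closed ideals.

The main step is an approximate division theorem. If $f$ is formally divisible by a matrix $G$ at $a$, then it is divisible,
up to a very small error, on complex polydiscs of radius about $N/\mu_N$, where $\mu_N=M_N/M_{N-1}$.
Their centers may be as far from $a$ as the width of the matching cutoff functions.
We prove this only for $N$ in a set of \emph{good indices}. That is enough for approximation, and every admissible sequence
has infinitely many good indices.

Several ingredients are classical: almost analytic extensions \cite{Dynkin80,FNRS20}, Bang's estimate for flat functions \cite{Bang53},
local uniformization in the manner of \cite{Zariski40,RSW03,BM04}, and the Weierstrass induction from Oka's coherence theorem.
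Propagation of smallness along the complex zero set is used in \cite{BK26} to divide by analytic germs in the plane,
under a growth condition on $M$. Our condition \eqref{eq:plateau} is an analogue of that condition along a subsequence.

Section~\ref{sec:weights} fixes the notation and selects the good indices.
In Section~\ref{sec:charts} we solve linear systems modulo flat germs after blowing up.
In Section~\ref{sec:division} we estimate the flat error and obtain approximate division.
The results above are proved in Section~\ref{sec:proof} and specialized to the classical classes in Section~\ref{sec:classical}.
Appendix~\ref{appendix} contains variants of three known lemmas.

\section{Weights}\label{sec:weights}

Functions are complex valued, $|\cdot|$ is the maximum norm on $\C^n$, and $D(x,r)$ is the open polydisc with center $x$ and radius $r$.
The letter $C$ denotes constants that may change from line to line.

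\subsection{Weight sequences}

We write $M_k=\mu_0\mu_1\cdots\mu_k=k!\,m_k$ with $\mu_0=1$, and $\de_k:=k/\mu_k=m_{k-1}/m_k$ for $k\ge1$.
We call $M$ \emph{admissible} if $1\ge\de_1\ge\de_2\ge\cdots$ and $\de_k\to0$. For $N\ge1$ set
\[
  r_N:=\sum_{k>N}\frac1{\mu_k},\qquad \ta_N:=\min\{1,\de_N+r_N\},\qquad \ve_N:=\frac{M_N}{\mu_N^N}.
\]
If $M$ is quasianalytic, then $r_N=\infty$ and $\ta_N=1$. Otherwise $\ta_N\to0$, and $\ta_N$ is essentially the quantity that defines
the derived sequence $S(M)$ in \cite{NRS}. Since $e^{-N}\le N!/N^N\le1$,
\begin{equation}\label{eq:eps}
  e^{-N}m_N\de_N^N\le\ve_N\le m_N\de_N^N=\prod_{k=1}^N\frac{\de_N}{\de_k}\le\frac{\de_N}{\de_1}\le1 .
\end{equation}

\subsection{Weight matrices and function spaces}

A \emph{weight matrix} is a family $\fM=\{M^{(x)}:x>0\}$ of weight sequences that increases with $x$.
Suppose that all its members are admissible, and consider the condition
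\begin{equation}\label{eq:dc}
  \exists C\ \forall k: M_{k+1}\le C^{k+1}M'_k .
\end{equation}
We call $\fM$ \emph{R-admissible} if for each $M\in\fM$ there is $M'\in\fM$ with \eqref{eq:dc},
and \emph{B-admissible} if for each $M'\in\fM$ there is $M\in\fM$ with \eqref{eq:dc}.

For open $V\subseteq\R^n$ let $\cB^M_\si(V)$ be the Banach space of smooth $g$ with
$\sup_{x\in V,\,\al}|\p^\al g(x)|/(\si^{|\al|}M_{|\al|})<\infty$.
We say that $g$ is \emph{of class $M$} on $V$ if it lies in $\cB^M_\si(V)$ for some $\si$. The Roumieu and Beurling classes are
\[
  \cE^{\{\fM\}}(\Omega):=\on{proj}_{V\Subset\Omega}\on{ind}_{M\in\fM,\,\si>0}\cB^M_\si(V),\qquad
  \cE^{(\fM)}(\Omega):=\on{proj}_{V\Subset\Omega}\on{proj}_{M\in\fM,\,\si>0}\cB^M_\si(V).
\]
The ring $\cJ$ carries the finest locally convex topology for which all maps $j^\infty_0:\cB^M_\si(V)\to\cJ$, where $0\in V$, are continuous.
We write $T^k_xg$ for the Taylor polynomial of degree $<k$ of $g$ at $x$, viewed as a function on $\C^n$.

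\subsection{The derived sequences $W^N$}

From here to the end of Section~\ref{sec:division}, $M$ is a fixed admissible sequence. Put
\[
  W^N_k:=\prod_{i=1}^k\max\{\mu_i,\mu_N\},\qquad
  |g|_{N,\si,X}:=\sup_{x\in X,\,\al}\frac{|\p^\al g(x)|}{\si^{|\al|}W^N_{|\al|}} .
\]
Then $W^N_k=\mu_N^k$ for $k\le N$ and $W^N_k=M_k/\ve_N$ for $k\ge N$. For all $k,K\in\N$,
\begin{equation}\label{eq:W}
  M_k\le W^N_k,\qquad k!\,\de_N^{-k}\le W^N_k,\qquad \mu_N^K\ve_NW^N_k\le \ve_NW^N_{k+K}\le M_{k+K}.
\end{equation}
Log-convexity of $W^N$ gives $|gh|_{N,2\si,X}\le|g|_{N,\si,X}|h|_{N,\si,X}$. By \eqref{eq:W},
\begin{equation}\label{eq:conv}
  |g|_{N,\si,X}\le\mu_N^K\ve_N\quad\Longrightarrow\quad|\p^\al g|\le\mu_N^{-1}\si^{|\al|}M_{|\al|+K+1}\ \text{ on }X.
\end{equation}

Let $(a_i)_{i\ge1}$ be positive, decreasing, and summable. The infinite convolution of the normalized indicator functions of the cubes
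$[-a_i,a_i]^n$ is a smooth probability density $\psi$ with
\begin{equation}\label{eq:moll}
  \on{supp}\psi\subseteq\Big\{|x|\le\sum_ia_i\Big\},\qquad \|\p^\al\psi\|_{L^1}\le(a_1\cdots a_{|\al|})^{-1};
\end{equation}
cf.\ \cite[Theorem 1.3.5]{Hormander}. For $a_i=c/\max\{\mu_i,\mu_N\}$ the radius is $c(\de_N+r_N)$ and the bound is $c^{-|\al|}W^N_{|\al|}$.
Suppose that $M$ is non-quasianalytic, $Z\neq\emptyset$ is compact, and $K\ge1$.
Convolving $\psi$ with an indicator function we get, for large $N$, functions $\chi_N$ with
\begin{equation}\label{eq:cutoff}
  \chi_N=1\text{ near }Z,\qquad\on{supp}\chi_N\subseteq\{\on{dist}(\cdot,Z)<\ta_N/K\},\qquad|\chi_N|_{N,4K,\R^n}\le1.
\end{equation}

\subsection{Good indices}

\begin{lemma}\label{lem:good}
There are an infinite set $\cN\subseteq\N_{\ge1}$ and $C_0\ge1$ such that one of the following holds.
\begin{enumerate}
\item[(A)] $r_N\le C_0\de_N$ for all $N\in\cN$.
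\item[(B)] $r_k/\de_k\to\infty$, and for each $N\in\cN$ there is $N'>N$ with
\[
  \de_N\le2\de_{N'},\qquad\ta_N\le C_0r_{N'},\qquad\ve_N\ge C_0^{-N}.
\]
Moreover, as $N\to\infty$ in $\cN$, we have $N'/N\to\infty$ and
\begin{equation}\label{eq:plateau}
  \min\{\ta_N,\de_N^\kappa\}=O\big(\de_N\log(N'/N)\big)\quad\text{for every }\kappa>0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
If (A) cannot be achieved, then $r_k/\de_k\to\infty$. For large $l$ let $k_l$ be the number of $k$ with $\de_k>2^{-l}$, and put
\[
  L_l:=\log\frac{k_{l+1}}{k_l},\qquad\la_l:=\sum_{k_l<k\le k_{l+1}}\frac1{\mu_k}\le2^{-l}L_l .
\]
Then $r_{k_l}=\sum_{i\ge l}\la_i$. We select infinitely many $l$ as follows.

\emph{Case 1: $\limsup\la_l^{1/l}\ge1$.} Take a sequence of $l$ along which $\la_l\ge2^{-o(l)}$. Then $L_l\ge2^{l/2}$ for large $l$.

\emph{Case 2: $\la_lq^{-l}\to0$ for some $q\in(0,1)$.} Take the infinitely many $l$ with
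$0<\la_lq^{-l}=\max_{i\ge l}\la_iq^{-i}$. For them $r_{k_l}\le C\la_l\le C2^{-l}L_l$.
Since $2^lr_{k_l}\ge r_k/(2\de_k)$ for $k=k_l+1$, we again have $L_l\to\infty$.

For the large selected $l$ put $N:=\lceil k_le^{L_l/3}\rceil$ and $N':=\lceil k_le^{2L_l/3}\rceil$.
Then $\de_N$ and $\de_{N'}$ lie in $(2^{-l-1},2^{-l}]$, and
\[
  \log(N'/N)\ge L_l/4,\qquad r_{N'}\ge2^{-l}L_l/8+r_{k_{l+1}}\ge(\de_N+r_{k_l})/16 .
\]
In Case 1 we have $\de_N^\kappa\le\la_l\le2^{-l}L_l$ for large $l$. In Case 2 we have $\ta_N\le C2^{-l}L_l$. This gives \eqref{eq:plateau}.

It remains to bound $\ve_N$. By \eqref{eq:eps}, $\log(1/\ve_N)\le2N+\Sigma$, where $\Sigma:=\sum_{k\le k_l}\log(\de_k/\de_N)$.
As $k_lL_l\le3N$, it suffices to show $\Sigma\le Ck_lL_l$. In Case 1 this follows from $\Sigma\le k_l(l+1)$.
In Case 2 we use $\de_i\le Cr_i$, which gives $r_{i-1}/r_i\le1+C/i$. Hence, for $k\le k_l$,
\[
  \de_k\le Cr_k\le C(k_l/k)^Cr_{k_l}\le C(k_l/k)^CL_l\,\de_N .
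\]
Now take logarithms and use $\sum_{k\le k_l}\log(k_l/k)\le k_l$.
\end{proof}

We fix such a set $\cN=\cN(M)$ of \emph{good indices}.

\section{Linear systems in almost analytic charts}\label{sec:charts}

We will study $f(x+\eta w)$ as a function of $w\in\C^n$, with the center $x$ and the radius $\eta$ as parameters.
Only the parameters are blown up. Below, $t^\ga$ stands for $\eta$, and $t^\be$ for a bound on $|x|$.

\subsection{Charts}

A \emph{chart} consists of finitely many complex variables $u=(t,v)$, where $t=(t_1,\dots,t_s)$ and $v=(v_1,v_2,\dots)$ may be empty,
and of multiindices $\be,\ga\in\N^s$ with $0\ne\be\le\ga$. We put
\[
  d(u):=|t^\ga|+|\Im t^\be|+|t^\be|\,|\Im u| .
\]
Let $w\in\C^n$, $n\ge0$, be further variables. A $C^\infty$-germ $\psi(u,w)$ at $0$ is \emph{negligible} if,
on some fixed neighborhood of $0$, every real partial derivative of $\psi$ satisfies
\[
  |D^\al\psi(u,w)|\le C^{k+1}m_{k+K}\,d(u)^k\quad\text{for all }k\in\N,
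\]
with $C$ and $K$ depending on $\al$. The negligible germs form an ideal of flat germs.

Let $\cA_n$ be the ring of $C^\infty$-germs $\vh(u,w)$ that are holomorphic in $w$ and have negligible $\db_u\vh$.
It is stable under differentiation and under setting a variable equal to $0$. If $\vh(0)\ne0$, then $\vh$ is invertible in $\cA_n$.
The Taylor series $\wh\vh$ lies in $\C[[u,w]]$, and we write $\wh\cA_n$ for the ring of these series.
We call $\vh\in\cA_0$ \emph{real} if it is real at real points.
Since $\cA_0$ is stable under $\vh\mapsto\ol{\vh(\ol u)}$, each $\vh\in\cA_0$ has the form $\vh_1+i\vh_2$ with real $\vh_1,\vh_2\in\cA_0$.

\begin{lemma}\label{lem:ring}
\begin{enumerate}
\item If $\vh\in\cA_n$ and $t^\al$ divides $\wh\vh$, then $\wh\vh=t^\al\wh\psi$ with $\psi\in\cA_n$.
If $\vh$ is real, or independent of some $v_i$, then so is $\psi$.
\item Let $\psi(u',v_i)\in\cA_0$ be real, with $\psi(0)=0\ne\p_{v_i}\psi(0)$.
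Then there is a real $\vh(u')\in\cA_0$ with $\vh(0)=0$ and $\psi(u',\vh(u'))=0$.
\item Weierstrass preparation and division with respect to $w_n$ hold in $\cA_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) To divide by $t_i$ take $\int_0^1(\p_{t_i}\vh)(\dots,\theta t_i,\dots)\,d\theta$.
It lies in $\cA_n$, because replacing $t_i$ by $\theta t_i$ does not increase $d$.

(2) The smooth implicit function theorem gives $\vh$, and $\vh$ is real at real points by uniqueness.
So $|\Im\vh(u')|\le C|\Im u'|$, and the substitution $v_i=\vh(u')$ preserves negligibility.
Applying $\db$ to $\psi(u',\vh(u'))=0$ shows that $\db\vh$ is negligible.

(3) Let $\Delta\in\cA_n$ be regular in $w_n$. The power sums of its small roots, which determine its Weierstrass polynomial $\Pi$,
and the quotient of $\vh\in\cA_n$ by $\Pi$ are
\[
  \frac1{2\pi i}\oint\ze^k\,\frac{\p_{w_n}\Delta}{\Delta}(u,w',\ze)\,d\ze,\qquad
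  \frac1{2\pi i}\oint\frac\vh\Pi(u,w',\ze)\,\frac{d\ze}{\ze-w_n}.
\]
Here $w=(w',w_n)$, and the contour is a fixed small circle on which the denominators do not vanish.
Differentiation under the integral sign shows that these germs lie in $\cA_{n-1}$ and $\cA_n$, respectively.
\end{proof}

We use the following \emph{elementary substitutions} $u=\pi(\wt u)$. Variables that are not mentioned are unchanged.
\begin{enumerate}
\item[(E1)] $t_i=\wt t^{\,\al_i}$ for $1\le i\le s$, where $\al_1,\dots,\al_s\in\N^s$ are linearly independent.
\item[(E2)] $v_i=\wt v_i+\vh(t,v_1,\dots,v_{i-1})$, where $\vh\in\cA_0$ is real and $\vh(0)=0$.
\item[(E3)] $v_i=t^\nu(\la+\wt v_i)$, where $0\ne\nu\in\N^s$ and $\la\in\R$.
\item[(E4)] $v_i=0$, or $v_i=\pm\wt t_{s+1}$ with a new $t$-variable. In both cases $v_i$ is removed.
\end{enumerate}
Each of them turns $t^\be$ and $t^\ga$ into monomials, whose exponents define the new chart.
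Since $\pi$ is smooth and maps real points to real points, $|\Im\pi(\wt u)|\le C|\Im\wt u|$.
Hence $d\circ\pi$ is at most a constant times the function $d$ of the new chart.
By the chain rule, composition with $\pi$ maps $\cA_n$ into the corresponding ring of the new chart.
On $\C[[u,w]]$ we let $\pi$ act by substitution of $\wh\pi$. This action is injective for (E1)--(E3).
We keep the names of germs and variables after a substitution.

\subsection{Monomialization along a sequence}

A chart is \emph{marked} if it comes with real points $P_j\to0$ whose $t$-coordinates are positive and such that,
for each $0\ne\nu\in\Q^s$, $t^\nu(P_j)$ tends to $0$ or to $\infty$.
We write $\nu\succ0$ in the first case. This makes $\Q^s$ a totally ordered vector space.

A \emph{transform} of a marked chart is obtained by finitely many steps, each leading to a marked chart.
A step is a passage to a subsequence, or an elementary substitution with $\pi(\wt P_j)=P_j$.
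A marked chart is \emph{minimal} if no transform has fewer $v$-variables.
Every marked chart has a minimal transform. Transforms of a minimal chart are minimal and do not use (E4).

\begin{lemma}\label{lem:perron}
\begin{enumerate}
\item Given finitely many $\nu\succ0$, there is a transform by {\rm(E1)} in which each $t^\nu$ is a monomial with exponent in $\N^s\setminus\{0\}$.
In particular, any finite set of monomials in $t$ can be made totally ordered by divisibility.
\item In a minimal chart, for each $v_i$ there are $\nu\succ0$ and a subsequence along which $(v_i/t^\nu)(P_j)$ tends to some $\la\in\R\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $b_1,\dots,b_s\succ0$ be a basis of $\Q^s$, at first the standard one, and let $\nu=\sum c_ib_i\succ0$.
If some $c_k<0$, then some $c_i>0$. Put $b:=c_ib_i+c_kb_k$. If $b\succ0$, replace $b_i$ by $b$. Otherwise replace $b_k$ by $-b$.
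The cone spanned by the basis grows, and $\nu$ has fewer non-zero coordinates.
By repetition we find a basis whose cone contains the standard basis and all given $\nu$.
Divide the $b_i$ by a common denominator of the coordinates of these vectors, and take the $t^{b_i}$ as new variables.

(2) If $v_i(P_j)=0$ infinitely often, then (E4) would remove $v_i$. So we may assume that $v_i(P_j)$ is non-zero and of constant sign.
Suppose that no $\nu\in\Q^s$ gives a finite non-zero limit along a subsequence.
Then, along a diagonal subsequence, every $|v_i/t^\nu|(P_j)$ tends to $0$ or $\infty$.
So $v_i=\pm\wt t_{s+1}$ gives a marked chart, contrary to minimality. Finally $\nu\succ0$, because $v_i(P_j)\to0$.
\end{proof}

\begin{proposition}\label{prop:mono}
In a minimal chart, let a subset of $\wh\cA_0$ generate a non-zero ideal of $\C[[u]]$.
Then in some transform it generates an ideal of the form $(t^\al)$.
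\end{proposition}

\begin{proof}
We prove this by induction on $i$ for germs depending only on $t,v_1,\dots,v_i$, with transforms that do not involve the other variables.
Call a series \emph{normal} if it is a monomial in $t$ times a unit. Transforms preserve normality.

It suffices to make a single series $\wh\vh\ne0$ with real $\vh$ normal.
Indeed, Lemma~\ref{lem:perron}(1) then settles finite sets of real germs.
If $\vh_1,\vh_2$ are real and $(\wh\vh_1,\wh\vh_2)=(t^\al)$, then $\wh\vh_1+i\wh\vh_2$ is normal.
So all finite sets are settled, and $\C[[u]]$ is Noetherian.

Let $i=0$. The set of exponents occurring in $\wh\vh$ has finitely many minimal elements.
After (E1), one of the corresponding monomials divides the others. As (E1) is injective on exponents, $\wh\vh$ is then normal.

Let $i\ge1$. Write $y=v_i$, $u'=(t,v_1,\dots,v_{i-1})$, and $\wh\vh=\sum_k\wh\vh_k(u')y^k$.
Apply the induction hypothesis to the $\wh\vh_k$. By Lemma~\ref{lem:ring}(1) we may divide by the resulting monomial.
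So we may assume that $\wh\vh(0,y)$ has finite order $b$. If $b=0$ we are done. We show how to decrease $b\ge1$.

Apply Lemma~\ref{lem:ring}(2) to $\p_y^{b-1}\vh$. After (E2) we have $\wh\vh_{b-1}=0$.
By the induction hypothesis we make the non-zero $\wh\vh_k$ with $k\le b-2$ normal. These steps do not change $\wh\vh(0,y)$. Thus
\[
  \wh\vh=\sum_{k\in\Lambda}e_k\,t^{\al_k}y^k,\qquad b\in\Lambda\subseteq\{0,\dots,b\}\setminus\{b-1\},
\]
with units $e_k$. By Lemma~\ref{lem:perron} we may assume that $(y/t^\nu)(P_j)\to\la\ne0$ with $0\ne\nu\in\N^s$,
and that one of the monomials $t^{\al_k+k\nu}$, say $t^\al$, divides all the others.
Substitute $y=t^\nu(\la+\wt y)$. Then $\wh\vh=t^\al\wh\psi$ with real $\psi\in\cA_0$, and
\[
  \wh\psi(0,\wt y)=F(\la+\wt y),\qquad F(Y):=\sum_{k:\ \al_k+k\nu=\al}e_k(0)Y^k .
\]
The polynomial $F\ne0$ has degree at most $b$ and no term of degree $b-1$. As $\la\ne0$, it is not divisible by $(Y-\la)^b$.
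So $\wh\psi(0,\wt y)$ has order less than $b$.
\end{proof}

\subsection{Linear systems}

We write $[t^{-1}]$ for localization at $t_1\cdots t_s$.

\begin{proposition}\label{prop:linear}
In a minimal chart, let $\Gamma$ be a matrix and $\vh$ a vector with entries in $\wh\cA_n$.
If $\Gamma Y=\vh$ is solvable over $\C[[u,w]][t^{-1}]$, then in some transform it is solvable over $\wh\cA_n[t^{-1}]$.
\end{proposition}

\begin{proof}
We use induction on $n$, and may assume $\Gamma\ne0$.
Keep a maximal set of rows of $\Gamma$ that are linearly independent over the field of fractions.
As the system is solvable, the other equations follow from these. This remains true in all transforms, by injectivity.
So we may assume that $\Gamma$ has full row rank. Let $\Delta_0\ne0$ be a maximal minor.

Apply Proposition~\ref{prop:mono} to the coefficients of $\Delta_0$ as a series in $w$.
By Lemma~\ref{lem:ring}(1), we get $\Delta_0=t^\al\Delta$ with $\Delta\in\wh\cA_n$ and $\Delta(0,w)\ne0$.
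Cramer's rule gives a matrix $\Gamma'$ over $\wh\cA_n[t^{-1}]$ with $\Gamma\Gamma'=\Delta\on{Id}$.
If $\Delta$ is a unit, in particular if $n=0$, we are done.

Otherwise, after a linear change of $w$, $\Delta$ is a unit times a Weierstrass polynomial $\Pi\in\wh\cA_{n-1}[w_n]$.
Because of $\Gamma'$, it suffices to solve $\Gamma Y\equiv\vh$ modulo $\Pi$.
We look for $Y$ polynomial in $w_n$ of degree less than $\deg\Pi$.
By Lemma~\ref{lem:ring}(3), the congruence is a linear system over $\wh\cA_{n-1}$ for the coefficients of $Y$.
The remainder of the given formal solution modulo $\Pi$ solves this system over $\C[[u,w']][t^{-1}]$.
The induction hypothesis completes the proof.
\end{proof}

\section{Approximate division}\label{sec:division}

\subsection{The size of flat germs}

\begin{proposition}\label{prop:flat}
In any chart, let $R\in\cA_n$ with $\wh R=0$. Let $N_j\in\cN$ tend to $\infty$, and let $P_j\to0$ be real points with positive $t$-coordinates and
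\[
  t^\be(P_j)=o(\ta_{N_j}),\qquad t^\ga(P_j)=o(\de_{N_j}).
\]
Then there are $K_0$ and $c_0>0$ such that $|R(P_j,w)|\le\mu_{N_j}^{K_0}\ve_{N_j}$ for $|w|\le c_0$ and large $j$.
\end{proposition}

\begin{proof}
We work on a small closed polydisc of radius $c_0$, on which
\begin{equation}\label{eq:R}
  |R|\le C,\qquad|\db_uR|\le C^{k+1}m_{k+K}\,d(u)^k\quad(k\in\N).
\end{equation}
Write $N=N_j$, $\rho=t^\be(P_j)$, and $\eta=t^\ga(P_j)$. Constants do not depend on $j$ or $w$, and $j$ is large.

\emph{Case {\rm(A)}.} If $\be_i>0$, then $d=0$ on the hyperplane $\{t_i=0\}$. So every derivative of $R$ is holomorphic on this hyperplane.
Being flat at $0$, it vanishes there. Thus $R$ is flat on $\{t^\be=0\}$, and $\Psi:=R/t^{k\be}$ is smooth for each $k$.
Since $d\le C|t^\be|$, we have $|\db\Psi|\le C^{k+1}m_{k+K}$. On the torus $|t_1|=\dots=|t_s|=c_0$ we have $|\Psi|\le C^{k+1}$.
Lemma~\ref{lem:pompeiu}(1) and the maximum principle, applied to each $t_i$ in turn, give $|\Psi|\le C^{k+1}m_{k+K}$ on the polydisc.
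Take $k=N-K$. Since $\rho=o(\de_N)$, \eqref{eq:eps} yields
\[
  |R(P_j,w)|\le Cm_N(C\rho)^{N-K}\le Cm_N(\de_N/e)^{N-K}\le\mu_N^{K+1}\ve_N .
\]

\emph{Case {\rm(B)}.} We reach $P_j$ in two moves. The first lies inside a hyperplane on which $t^\ga=0$, and the second is transversal to it.

Among the $i$ with $\ga_i>0$ choose one with $t_i(P_j)$ minimal. Then $t_i(P_j)\le\eta^{1/|\ga|}$. Put
\[
  \de:=\de_{N'},\qquad N'':=N'-K,\qquad\ell_1:=\max\{\de,\min\{\rho,t_i(P_j)\}\},\qquad\ell_2:=\max\{\de,\rho\}.
\]
By Lemma~\ref{lem:good} and \eqref{eq:eps},
\begin{equation}\label{eq:sizes}
  \eta=o(\de),\qquad\ell_1=o\big(\de\log(N'/N)\big),\qquad\ell_2/r_{N'}\to0,\qquad\log(1/\de)=o(N').
\end{equation}
For $|z_1|\le2\ell_1$ and $|z_2|\le2\ell_2$, let $u(z)$ arise from $P_j$ by multiplying the coordinate $t_i$ by $z_1/\ell_1$
and all other coordinates by $z_2/\ell_2$. If $\be_i>0$, then $\rho\le t_i(P_j)$.
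So $\be_i\rho+\rho\,t_i(P_j)\le C\ell_1$ in any case, and therefore
\[
  d(u(z))\le C\big(\eta|z_1|/\ell_1+|\Im z_1|+|\Im z_2|\big).
\]
The function $\vh(z):=R(u(z),w)$ is bounded by $C$ and satisfies
\begin{equation}\label{eq:phi}
  |\db\vh(z)|\le\de^{-1}C^{k+1}m_{k+K}\big(\eta|z_1|/\ell_1+|\Im z_1|+|\Im z_2|\big)^k\quad(k\in\N).
\end{equation}
It is flat at $0$, because $\wh R=0$ and $R$ is holomorphic in $w$. We must estimate $\vh(\ell_1,\ell_2)=R(P_j,w)$.

\emph{First move.} Let $y\in[0,\ell_2]$. Put $A_k:=\prod_{l=1}^k\max\{\de_l^{-1},\de^{-1}\}$.
Then $A_k\ge\max\{m_k,\de^{-k}\}$, and $A_k=\de^{-k}$ for $k\le N'$.
Apply Lemma~\ref{lem:pompeiu}(2) to $\ze\mapsto\vh((0,y)+\ze\xi)$ on $|\ze|\le\de$, where $\xi\in\C^2$ and $|\xi|\le1$.
By \eqref{eq:phi} and $\eta\le\ell_1$, there is a constant $B\ge1$ such that the $k$-th Taylor coefficient is at most $B^{k+1}A_{k+K}$ in modulus.
The remainder of order $k$ is at most $2B^{k+1}A_{k+K}|\ze|^k$ for $|\ze|\le\de/2$. The Cauchy estimates in $\xi$ give
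\[
  \Phi_k(y):=\max_{|\al|=k}|\p_z^\al\vh(0,y)|\le B^{k+1}k!\,A_{k+K}=:V_k .
\]
Since $\db\vh$ is flat at $(0,y)$, the $y$-derivative of $\p^\al_z\vh(0,y)$ is $\p_{z_2}\p_z^\al\vh(0,y)$.
The quotients $V_k/V_{k-1}$ increase, and for $k>N''$ they are at most $B\mu_{k+K}$.
So $\sum_{k>N''}V_{k-1}/V_k\ge r_{N'}/B>4\ell_2$. Lemma~\ref{lem:bang} yields
\[
  \Phi_k(\ell_2)\le2^{k-N''}B^{k+1}k!\,\de^{-k-K}\quad(k\le N'').
\]
Together with the remainder estimate of order $N''$ this shows
\begin{equation}\label{eq:start}
  |\vh(z_1,\ell_2)|\le4B\de^{-K}2^{-N''}\quad\text{for }|z_1|\le\de/(4B).
\end{equation}

\emph{Second move.} Let $\theta=c\de$ with a small constant $c\le1/(4B)$, and let $U\subseteq\C$ be the $\theta$-neighborhood of $[0,\ell_1]$.
Use \eqref{eq:phi} with $k=N''$ and $m_{N'}\le\de^{-N'}$. On $U$ we get
\[
  |\db\vh(\cdot,\ell_2)|\le C\de^{-K-1}\big(C(2\eta+\theta)/\de\big)^{N''}\le C\de^{-K-1}2^{-N''}.
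\]
By Lemma~\ref{lem:pompeiu}(1), \eqref{eq:sizes}, and \eqref{eq:start}, there is a holomorphic $\psi$ on $U$ with
\[
  |\vh(\cdot,\ell_2)-\psi|\le e^{-N'/2}\text{ on }U,\qquad|\psi|\le C\text{ on }U,\qquad|\psi|\le e^{-N'/2}\text{ on }D(0,\theta).
\]
Apply the three circles theorem with radii $\theta/4,\theta/2,\theta$ at successive centers in $[0,\ell_1]$ that are at most $\theta/4$ apart.
Each step halves the exponent. So, by \eqref{eq:sizes},
\[
  |\psi(\ell_1)|\le C\exp\big(-N'\,2^{-4\ell_1/\theta-2}\big)\le C\exp\big(-\sqrt{NN'}\big).
\]
Since $N'/N\to\infty$, we conclude that $|R(P_j,w)|\le C_0^{-N}\le\ve_N$.
\end{proof}

\subsection{Division on small polydiscs}

Let $f$ be a $p$-vector and $G$ a $p\times q$-matrix of smooth functions. For real $x$ consider the following property.
\begin{quote}
$\mathrm D_K(x,N)$: there is a holomorphic map $H:D(x,\de_N/K)\to\C^q$ with
\[
  |H|\le\mu_N^K\quad\text{and}\quad|T^N_xf-(T^N_xG)\,H|\le\mu_N^K\ve_N .
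\]
\end{quote}
It becomes weaker as $K$ increases.

\begin{theorem}\label{thm:local}
Let $f$ and $G$ be of class $M$ near $a\in\R^n$, and assume that $j^\infty_af\in(j^\infty_aG)\,\C[[x-a]]^q$.
Then there is $K\in\N_{\ge1}$ such that $\mathrm D_K(x,N)$ holds for all $N\in\cN$ with $N\ge K$ and all $x\in\R^n$ with $|x-a|\le\ta_N/K$.
\end{theorem}

\begin{proof}
Let $a=0$. If the assertion fails, then for each large $j$ there are $N_j\in\cN$ and $x_j\in\R^n$ such that
$N_j\ge j$, $|x_j|\le\ta_{N_j}/j$, and $\mathrm D_j(x_j,N_j)$ is false. Put
\[
  \rho_j:=j^{-1/3}\ta_{N_j},\qquad\eta_j:=j^{-2/3}\de_{N_j}.
\]
Consider the chart with $t=(t_1,t_2)$, $v\in\C^n$, $t^\be=t_1$, $t^\ga=t_1t_2$, and the points $P_j=(\rho_j,\eta_j/\rho_j,x_j/\rho_j)\to0$.
Along a subsequence, either this chart is marked, or $\eta_j/\rho_j^{1+\nu}$ has a limit in $(0,\infty)$ for some rational $\nu>0$.
In the second case we redefine $\eta_j:=\rho_j^{1+\nu}$, which changes it by a bounded factor.
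We then use a single variable $t$ with $t(P_j)=\rho_j^{1/\be}$, where $\be$ is a denominator of $\nu$ and $\ga=(1+\nu)\be$.
In both cases we have a marked chart in which, with $X:=t^\be v$,
\begin{equation}\label{eq:marks}
  t^\be(P_j)=\rho_j,\qquad t^\ga(P_j)=\eta_j,\qquad X(P_j)=x_j .
\end{equation}
Moreover, $\eta_j=o(\de_{N_j})$, $\de_{N_j}/j=o(\eta_j)$, and $\eta_j^{-1}\le\mu_{N_j}$ for large $j$.

For an entry $g$ of $f$ or $G$ let $\wt g$ be the extension from Lemma~\ref{lem:dynkin}. For $|w|<1$ set
\[
  g^\sharp(u,w):=\frac1{(2\pi i)^n}\int_{|\ze_1|=\dots=|\ze_n|=1}\frac{\wt g(X(u)+t^\ga\ze)}{\prod_k(\ze_k-w_k)}\,d\ze .
\]
Since $|\Im(X(u)+t^\ga\ze)|\le Cd(u)$, \eqref{eq:dynkin1} shows that $g^\sharp\in\cA_n$.
The integral reproduces polynomials in $\ze$, so the Taylor series of $g^\sharp$ is $(j^\infty_0g)(t^\be v+t^\ga w)$.
Thus $G^\sharp Y=f^\sharp$ is formally solvable.

Pass to a minimal transform and apply Proposition~\ref{prop:linear}. In a further transform there are $\al\in\N^s$ and $H_0\in\cA_n^q$ such that
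\[
  R:=t^\al f^\sharp-G^\sharp H_0\quad\text{satisfies}\quad\wh R=0 .
\]
Here \eqref{eq:marks} still holds, and $X$ is a smooth map that is real at real points.

We need a lower bound for $t^\al$. Let $Q_j$ arise from $P_j$ by raising every $t$-coordinate that is less than $\eta_j^2$ to $\eta_j^2$.
If $\ga_i>0$, then $t_i(P_j)\ge\eta_j$. So $t^\be$ and $t^\ga$ have the same values at $Q_j$ as at $P_j$.
Writing $N=N_j$ and $y_j=X(Q_j)$, we have
\[
  |y_j-x_j|\le C\eta_j^2,\qquad t^{-\al}(Q_j)\le\mu_N^{2|\al|}.
\]
Proposition~\ref{prop:flat} gives $|R(Q_j,w)|\le\mu_N^{K_0}\ve_N$ for $|w|\le c_0$.
By \eqref{eq:dynkin2} and \eqref{eq:eps}, $|\wt g-T^N_{x_j}g|\le C\ve_N$ on $D(x_j,2\eta_j)$ for large $j$. Hence
\[
  |g^\sharp(Q_j,w)-T^N_{x_j}g(y_j+\eta_jw)|\le C\ve_N\quad\text{for }|w|\le1/2 .
\]
For $z\in D(x_j,\de_N/j)$, the point $w=(z-y_j)/\eta_j$ tends to $0$ uniformly as $j\to\infty$. Therefore
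\[
  H(z):=t^{-\al}(Q_j)\,H_0\big(Q_j,(z-y_j)/\eta_j\big)
\]
is holomorphic on this polydisc. It satisfies $|H|\le\mu_N^{K_1}$ and $|T^N_{x_j}f-(T^N_{x_j}G)H|\le\mu_N^{K_1}\ve_N$, with $K_1$ independent of $j$.
So $\mathrm D_j(x_j,N_j)$ holds for large $j$ in our subsequence, a contradiction.
\end{proof}

\subsection{Gluing the quotients}

\begin{proposition}\label{prop:glue}
Let $V_0\Subset V\Subset\R^n$ be open, let $f$ and $G$ be of class $M$ on $V$, and let $K\ge1$.
There are $K'$ and $\si$ such that the following holds for all large $N\in\cN$.
If $\mathrm D_K(x,N)$ holds for all $x$ in a set $E\subseteq V_0$, then there is $h$ of class $M$ on $\R^n$ with
\[
  |f-Gh|_{N,\si,E}\le\mu_N^{K'}\ve_N .
\]
\end{proposition}

\begin{proof}
The constants $K'$ and $\si$ may increase during the proof. They do not depend on $N$ or $E$.
Let the entries $g$ of $f$ and $G$ lie in $\cB^M_{\si_0}(V)$. Put $c:=\min\{1/(2K),1/(en\si_0)\}$ and $B_x:=D(x,c\de_N)\cap\R^n$.

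On $B_x$, the derivatives of $g-T^N_xg$ of order $k\ge N$ are bounded by $C\si_0^kM_k=C\si_0^k\ve_NW^N_k$.
By Taylor's formula, those of order $k<N$ are bounded by
\[
  C\si_0^NM_N\frac{(nc\de_N)^{N-k}}{(N-k)!}\le C\si_0^k\ve_N\mu_N^k\,\frac{(N/e)^{N-k}}{(N-k)!}\le C(e\si_0)^k\ve_NW_k^N .
\]
For $x\in E$ let $H_x$ be given by $\mathrm D_K(x,N)$, and write
\[
  f-GH_x=(f-T^N_xf)-(G-T^N_xG)H_x+\big(T^N_xf-(T^N_xG)H_x\big).
\]
The Cauchy estimates and \eqref{eq:W} give
\begin{equation}\label{eq:localreal}
  |\p^\al H_x|\le\mu_N^K|\al|!\,(2K/\de_N)^{|\al|}\text{ on }B_x,\qquad|f-GH_x|_{N,\si,B_x}\le\mu_N^{K'}\ve_N .
\end{equation}

Tile $\R^n$ by cubes $Q$ of side $c\de_N/4$. Keep those for which some $x_Q\in E$ has distance at most $c\de_N/4$ from $Q$.
Let $\psi$ be as in \eqref{eq:moll} with $\sum a_i\le c\de_N/8$, and let $\chi_Q:=\mathbf 1_Q*\psi$.
Then $\on{supp}\chi_Q\subseteq B_{x_Q}$, the supports have bounded overlap, and $\sum\chi_Q=1$ near $E$.
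With $h_0:=\sum\chi_QH_{x_Q}$ we have, near $E$,
\begin{equation}\label{eq:h0}
  f-Gh_0=\sum_Q\chi_Q\,(f-GH_{x_Q}).
\end{equation}

\emph{Case {\rm(A)}.} We may take $a_i=c'/\max\{\mu_i,\mu_N\}$ with a small constant $c'$.
Then $|\chi_Q|_{N,1/c',\R^n}\le1$. By \eqref{eq:localreal} and \eqref{eq:h0}, $h=h_0$ is as required.

\emph{Case {\rm(B)}.} Take $a_i=c'\mu_N^{-1}\min\{1,2^{2N-i}\}$ with a small constant $c'$.
Then $|\p^\al\chi_Q|\le(\mu_N/c')^{|\al|}$ for $|\al|\le2N$.
So the derivatives of $f-Gh_0$ of order at most $N$ satisfy the required estimate on $E$.
Also $|\p^\al h_0|\le\mu_N^{K'}(\si_1\mu_N)^{|\al|}$ for $|\al|\le2N$, with a constant $\si_1$.
Since $\on{supp}h_0\subseteq V$, the Fourier transform satisfies
\[
  |\mathcal Fh_0(\xi)|\le\mu_N^{K'}\min\{1,(\si_1\mu_N/|\xi|)^{2N}\}.
\]
Put $\la:=C_0\si_1\mu_N$, and let $h$ be the inverse Fourier transform of $\mathbf 1_{\{|\xi|\le\la\}}\mathcal Fh_0$. For $N>n$ we get
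\[
  |\p^\al h|\le\mu_N^{K'}\la^{|\al|}\ \text{ for all }\al,\qquad
  |\p^\al(h-h_0)|\le\mu_N^{K'}C_0^{-2N}\la^{|\al|}\ \text{ for }|\al|\le N .
\]
Since $C_0^{-N}\le\ve_N$, the second bound gives the required estimate for $f-Gh$ in the orders $k\le N$.
The first bound shows that $h$ is of class $M$ and that $|f-Gh|_{N,\si,V}\le\mu_N^{K'}$.
This settles the orders $k>N$, because there $1\le C_0^k\ve_N$.
\end{proof}

\section{The spectral theorem}\label{sec:proof}

We begin with a standard observation. The $k$-jets at $a$ of the elements of $I$ form a finite dimensional space.
By Krull's intersection theorem, it follows that
\begin{equation}\label{eq:krull}
  f\text{ is a $C^\infty$-limit near $a$ of elements of }I\quad\Longrightarrow\quad j^\infty_af\in\wh I_a .
\end{equation}
This gives the inclusion $\subseteq$ in \eqref{eq:problem}. For the converse, fix $f\in\cE^p$ with $j^\infty_af\in\wh I_a$ for all $a\in\Omega$.
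Let $g_1,g_2,\ldots\in I$ be dense in $I$ for the $C^\infty$-topology, and let $G_q$ be the matrix with columns $g_1,\dots,g_q$.
By \eqref{eq:krull}, the $j^\infty_ag_i$ generate $\wh I_a$. So for each $a\in\Omega$ there is $q$ with
\begin{equation}\label{eq:formal}
  j^\infty_af\in(j^\infty_aG_q)\,\C[[x-a]]^q .
\end{equation}

\subsection{The quasianalytic Roumieu case}

Let $\fM$ be R-admissible and let all $M\in\fM$ be quasianalytic, so that $\ta_N=1$. Fix $V_0\Subset V\Subset\Omega$.

Suppose that \eqref{eq:formal} holds at $a$. By Theorem~\ref{thm:local}, Proposition~\ref{prop:glue}, and \eqref{eq:conv},
$f$ is a $C^\infty$-limit of functions $G_qh$ on a fixed neighborhood of $a$.
By \eqref{eq:krull}, \eqref{eq:formal} holds with the same $q$ on this neighborhood.
By compactness, a single $q$ works for all $a\in\ol V_0$.

Choose $M\in\fM$ such that $f$ and $G:=G_q$ are of class $M$ on $V$.
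By Theorem~\ref{thm:local} and compactness, there is $K$ such that $\mathrm D_K(x,N)$ holds for all $x\in V_0$ and all large $N\in\cN(M)$.
Proposition~\ref{prop:glue} with $E=V_0$ gives functions $h_N$, and $Gh_N\in I$.
By \eqref{eq:conv} and \eqref{eq:dc}, $Gh_N\to f$ in $\cB^{M'}_{\si'}(V_0)$ for some $M'\in\fM$ and $\si'>0$.
As $V_0$ was arbitrary, $f\in\ol I$.

\subsection{The non-quasianalytic Roumieu case}

Now let $\fM$ be R-admissible and contain a non-quasianalytic sequence.
Call an open set $U\subseteq\Omega$ \emph{harmless} if $\chi f\in\ol I$ for all $\chi\in\cE$ with compact support in $U$.
By partitions of unity, the union of all harmless sets is harmless. Let $S$ be its complement in $\Omega$.
If $S=\emptyset$, then $f\in\ol I$.

Suppose that $S\ne\emptyset$, and take $V_0\Subset V\Subset\Omega$ with $S\cap V_0\ne\emptyset$.
For each $q$ fix a non-quasianalytic sequence in $\fM$ such that $f$ and $G_q$ are of its class on $V$.
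Let $S_{q,K}$ be the set of $a\in S\cap V_0$ at which the conclusion of Theorem~\ref{thm:local} holds for $G_q$, this sequence, and $K$.
By \eqref{eq:formal}, these countably many sets cover $S\cap V_0$.
By Baire's theorem there are $q$, $K$, and an open $U\subseteq V_0$ with
\[
  \emptyset\ne S\cap U\subseteq\ol{S_{q,K}} .
\]
Write $G=G_q$, and let $M$ be the chosen sequence.

Let $\chi\in\cE$ have compact support in $U$, and put $Z:=S\cap\on{supp}\chi$. We claim that $\chi f\in\ol I$, and may assume $Z\ne\emptyset$.
For large $N\in\cN(M)$ the set $E_N:=\{\on{dist}(\cdot,Z)<\ta_N/K\}$ lies in $V_0$, and $\mathrm D_K(x,N)$ holds for all $x\in E_N$.
Let $h_N$ be given by Proposition~\ref{prop:glue} and $\chi_N$ by \eqref{eq:cutoff}. By \eqref{eq:conv} and \eqref{eq:dc},
\begin{equation}\label{eq:tozero}
  \chi_N(f-Gh_N)\to0\quad\text{in }\cB^{M'}_{\si'}(\R^n)
\end{equation}
for some $M'\in\fM$ and $\si'>0$. Now
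\[
  \chi f=\chi(1-\chi_N)f+\chi\chi_NGh_N+\chi\chi_N(f-Gh_N).
\]
The first term is in $\ol I$, because $\chi(1-\chi_N)$ has compact support in $\Omega\setminus S$.
The second is in $I$, and the third tends to $0$. This proves the claim.
So $U$ is harmless, which contradicts $S\cap U\ne\emptyset$.

\subsection{The Beurling case}

We use a reduction to the Roumieu case of the kind introduced in \cite{Komatsu79}.

\begin{lemma}\label{lem:reduction}
Let $\fM$ be B-admissible and $g_0,g_1,\ldots\in\cE^{(\fM)}(\Omega)^p$.
There is an R-admissible $\wt\fM$ such that all $g_i$ lie in $\cE^{\{\wt\fM\}}(\Omega)^p$ and
$\cE^{\{\wt\fM\}}(\Omega)\subseteq\cE^{(\fM)}(\Omega)$ continuously.
\end{lemma}

\begin{proof}
Let $V_j\Subset\Omega$ be an increasing exhaustion. For $j\ge1$ put
\[
  a^j_k:=\frac1{k!}\max_{i\le j,\,|\al|=k}\sup_{V_j}|\p^\al g_i|,\qquad b^j_k:=j^{-k}m_k^{(1/j)}.
\]
Each $b^j$ is log-convex with quotients tending to $\infty$, and $b^{j+1}\le b^j$.
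We define log-convex sequences $c^1\ge c^2\ge\cdots$ with $c^j_k=b^j_k$ for large $k$, starting with $c^1:=b^1$ and $k_0:=0$.
Given $c^j$, choose $k_j>k_{j-1}$ so large that $c^j_k=b^j_k$ and $a^j_k\le b^{j+1}_k$ for $k\ge k_j-1$,
and $\nu_j:=b^j_{k_j}/b^j_{k_j-1}\ge j$. Put
\[
  c^{j+1}_k:=c^j_k\quad(k\le k_j),\qquad c^{j+1}_k:=\max\{b^{j+1}_k,\ b^j_{k_j}\nu_j^{k-k_j}\}\quad(k\ge k_j).
\]
The limit $c=\lim c^j$ is log-convex with quotients tending to $\infty$, and $a^j_k\le c_k\le b^j_k$ for $k\ge k_j$.
Let $\wt\fM$ consist of the sequences $(k!\,c_{k+i}/c_i)_k$, $i\in\N$. It is R-admissible, and its Roumieu class contains all $g_i$.
We have $(c_k/m_k)^{1/k}\to0$ for all $M\in\fM$. By \eqref{eq:dc} the same holds for each shift of $c$, which gives the continuous inclusion.
\end{proof}

Apply the lemma to $g_0:=f$ and $g_1,g_2,\ldots$. By \eqref{eq:formal} and the Roumieu case, $f$ lies in the closure in
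$\cE^{\{\wt\fM\}}(\Omega)^p$ of the module generated by $g_1,g_2,\ldots$. Hence $f\in\ol I$.
The proof of Theorem~\ref{thm:main} is complete.

\subsection{Duality and the Borel image}

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
By the bipolar theorem, a weak$^*$-closed submodule is the annihilator of a closed submodule $I\subseteq\cE^p$.
Suppose that $f$ is annihilated by all distributions with one-point support that annihilate $I$.
Then every finite jet of $f$ is the jet of an element of $I$. So $j^\infty_af\in\wh I_a$ for all $a$, by Krull's theorem,
and $f\in I$ by Theorem~\ref{thm:main}. Apply the bipolar theorem again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:image}]
The coefficient functionals are continuous on $\cJ$, so $\ol J\subseteq J\,\C[[x]]$ by Krull's theorem.
Conversely, let $j^\infty_0f\in\cJ\cap J\,\C[[x]]$.
There are $M\in\fM$ and a row $G$, whose entries have their Taylor series in $J$, such that Theorem~\ref{thm:local} applies at $0$.
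For large $K$, Proposition~\ref{prop:glue} with $E=\{|x|<\ta_N/K\}$ gives functions $h_N$.
If $M$ is quasianalytic, then $f-Gh_N\to0$ in some $\cB^{M'}_{\si'}$ on a fixed neighborhood of $0$.
Otherwise \eqref{eq:tozero} holds with $Z=\{0\}$.
In both cases the elements $j^\infty_0(Gh_N)$ of $J$ tend to $j^\infty_0f$ in $\cJ$.
The remaining assertions follow because $\C[[x]]$ is Noetherian.
\end{proof}

\section{Classical cases}\label{sec:classical}

\subsection{Braun--Meise--Taylor classes}

For a weight function $\om$, the classes $\cE^{\{\om\}}$ and $\cE^{(\om)}$ are stable under differentiation,
and they coincide topologically with the classes of the associated matrix $\fM_\om$ \cite{RS14}.
Suppose that $\om(t)=o(t)$ and that $\om$ is equivalent to a concave weight function.
By \cite[Proposition 3]{RS20}, both classes are unchanged if each $m$ is replaced by its log-convex minorant.
Passing further to $\max\{1,m_k\}$, we get a matrix that is R- and B-admissible.

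\begin{theorem}\label{thm:BMT}
Let $\om(t)=o(t)$ be a weight function that is equivalent to a concave one.
Then \eqref{eq:problem} holds in $\cE^{\{\om\}}(\Omega)$ and in $\cE^{(\om)}(\Omega)$.
\end{theorem}

Among the weight functions with $\om(t)=o(t)$, these are exactly the ones whose classes are stable under composition \cite[Theorem 11]{RS20}.

By Fourier series, the dual of $\cE^{(\om)}(\mathbb T^n)$ is the space of all $c:\Z^n\to\C$ with $|c(k)|\le Ce^{C\om(|k|)}$ for some $C$.
Spectral synthesis holds in this space, whether or not $\int_1^\infty\om(t)t^{-2}\,dt$ converges.

\begin{corollary}
Let $\om$ be as in Theorem~\ref{thm:BMT}. Every weak$^*$-closed translation invariant subspace of this sequence space is the
weak$^*$-closed span of the sequences $P(k)e^{i\langle k,\theta\rangle}$ that it contains, where $P$ is a polynomial and $\theta\in\R^n$.
\end{corollary}

\begin{proof}
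Trigonometric polynomials are dense, so the annihilator of the subspace is a closed ideal $I\subseteq\cE^{(\om)}(\mathbb T^n)$.
Pull $I$ back by the real analytic retraction $(\C\setminus\{0\})^n\to\mathbb T^n$, apply Theorem~\ref{thm:BMT} to the ideal generated there,
and restrict to $\mathbb T^n$. This gives \eqref{eq:problem} for $I$. Now argue as for Corollary~\ref{cor:dual}.
\end{proof}

\subsection{Denjoy--Carleman classes}

Taking a constant matrix in Theorem~\ref{thm:main} gives the following.

\begin{theorem}
Let $m_k=M_k/k!$ be log-convex with $m_k^{1/k}\to\infty$, and let $M_{k+1}\le C^{k+1}M_k$ for all $k$.
Then \eqref{eq:problem} holds in $\cE^{\{M\}}(\Omega)$ and in $\cE^{(M)}(\Omega)$.
\end{theorem}

The closure in \eqref{eq:problem} cannot be omitted, even for ideals generated by one polynomial.
The ideal generated by $y^2+x^4$ is not closed in the strongly regular Roumieu classes \cite{Thilliez08},
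nor in certain quasianalytic ones \cite{BK26}.

\appendix

\section{}\label{appendix}

We prove three known facts in the form in which they were used.
The first is a $C^\infty$-version of Dyn'kin's extension theorem \cite{Dynkin80,FNRS20}.

\begin{lemma}\label{lem:dynkin}
Let $M$ be admissible and let $g$ be of class $M$ near $0\in\R^n$.
There is a $C^\infty$-extension $\wt g$ to a neighborhood $U$ of $0\in\C^n$ such that, for all $k\in\N$, $z\in U$, and $x\in U\cap\R^n$,
\begin{align}
  |D^\al\db\wt g(z)|&\le C_\al C^km_{k+|\al|+1}|\Im z|^k,\label{eq:dynkin1}\\
  |\wt g(z)-T^k_xg(z)|&\le C^{k+1}m_k|z-x|^k.\label{eq:dynkin2}
\end{align}
\end{lemma}

\begin{proof}
By Taylor's formula there is $A$ such that, for real $x,x'$ near $0$ and $|z-x|,|z-x'|\le r$,
\begin{equation}\label{eq:taylor}
  |T^k_xg(z)-T^k_{x'}g(z)|+|T^{k+1}_xg(z)-T^k_xg(z)|\le A(Ar)^km_k .
\end{equation}
Let $(\vh_Q)$ be a Whitney partition of unity on $\C^n\setminus\R^n$. The supports have bounded overlap.
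There are $x_Q\in\R^n$ and $r_Q>0$ with $|D^\al\vh_Q|\le C_\al r_Q^{-|\al|}$ and
$|z-x_Q|\le r_Q\le C|\Im z|$ on $\on{supp}\vh_Q$.
Let $k_Q$ minimize the log-convex sequence $l\mapsto(4Ar_Q)^lm_l$.
Near $0$, put $\wt g:=\sum\vh_QT^{k_Q}_{x_Q}g$ off $\R^n$ and $\wt g:=g$ on $\R^n$.

Let $z\in\on{supp}\vh_Q$, $x=\on{Re}z$, and $k\in\N$. For $l$ between $k$ and $k_Q$ we have $(4Ar_Q)^lm_l\le(4Ar_Q)^km_k$.
So \eqref{eq:taylor} with $r=2r_Q$ gives
\[
  |T^{k_Q}_{x_Q}g-T^k_xg|\le3A(4Ar_Q)^km_k\quad\text{on }D(z,r_Q).
\]
By the Cauchy estimates and the Leibniz rule, with $x$ held fixed under differentiation,
\[
  |D^\al(\wt g-T^k_xg)(z)|\le C_\al C^km_k|\Im z|^{k-|\al|}.
\]
For $k=|\al|+1$ this shows that all derivatives of $\wt g$ extend continuously to $\R^n$, so $\wt g$ is smooth.
It implies \eqref{eq:dynkin1}, since $\db T^k_xg=0$. Together with \eqref{eq:taylor} it implies \eqref{eq:dynkin2}.
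\end{proof}

\begin{lemma}\label{lem:pompeiu}
Let $\psi$ be smooth near the closure of an open set $U\subseteq D(0,\theta)\subseteq\C$.
\begin{enumerate}
\item On $U$, $\psi$ differs from a holomorphic function by at most $2\theta\sup_U|\db\psi|$.
\item Let $U=D(0,\theta)$, $|\psi|\le A$, and $|\db\psi(\ze)|\le a_k|\ze|^k$ for all $k$. Put $b_k:=A\theta^{-k}+2\theta a_k$.
Then the Taylor series of $\psi$ at $0$ has the form $\sum\psi_k\ze^k$ with $|\psi_k|\le b_k$, and
$|\psi(\ze)-\sum_{l<k}\psi_l\ze^l|\le2b_k|\ze|^k$ for $|\ze|\le\theta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $\ze$, the area integral of $(\pi|\xi-\ze|)^{-1}$ over $|\xi|<\theta$ is at most $2\theta$.
For (1), subtract from $\psi$ the convolution of $\mathbf 1_U\db\psi$ with $1/(\pi\ze)$.
For (2), insert
\[
  \frac1{\xi-\ze}=\sum_{l<k}\frac{\ze^l}{\xi^{l+1}}+\frac{\ze^k}{\xi^k(\xi-\ze)}
\]
into the Cauchy--Pompeiu formula.
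\end{proof}

The last lemma goes back to Bang \cite{Bang53}; the proof follows the one in \cite[Section 3]{Rainer22}.

\begin{lemma}\label{lem:bang}
Let $V_k>0$ have increasing quotients $\nu_k=V_k/V_{k-1}$. Let $\Phi_k:[0,\ell]\to[0,V_k]$ be continuous, with $\Phi_k(0)=0$ and
$\Phi_k(y)\le\Phi_k(x)+\int_x^y\Phi_{k+1}$ for $x\le y$.
If $4\ell<\sum_{k>N}1/\nu_k$, then $\Phi_k\le2^{k-N}V_k$ for $k\le N$.
\end{lemma}

\begin{proof}
Choose $L>N$ and $0=x_L\le\dots\le x_N=\ell$ with $x_l-x_{l+1}\le1/(4\nu_{l+1})$.
We claim that $\Phi_k\le2^{k-l}V_k$ on $[0,x_l]$ for $k\le l$. This is clear if $l=L$ or $k=l$.
By descending induction on $l$, and for fixed $l$ on $k<l$, we get on $[x_{l+1},x_l]$
\[
  \Phi_k\le2^{k-l-1}V_k+\frac{2^{k+1-l}V_{k+1}}{4\nu_{l+1}}\le2^{k-l}V_k .\qedhere
\]
\end{proof}

\end{document}
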